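\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sn}[1]{[\![#1]\!]}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Spectral methods for Langevin dynamics in high dimension: dimension-free error estimates and quasi-polynomial cost}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Poisson equation of Langevin dynamics can be solved by a deterministic spectral method at a cost which is not exponential in the number $D$ of degrees of freedom. The potential is a sum of analytic few-body terms on an arbitrary interaction network. It need not be convex, but its susceptibility should be uniformly bounded. Hermite polynomials of total degree $M$, composed with a transport map, give an error of order $\exp(-cM^{1/6})$, with constants independent of $D$. We then show that the rigidity matrix, Gibbs averages and the free energy can be evaluated by a cubature rule with quasi-polynomially many nodes. Transport coefficients, at any friction, are thus obtained within $\varepsilon$ in $\exp(\mathrm{polylog}(D/\varepsilon))$ operations and without random numbers. As an application, we obtain a deterministic quasi-polynomial algorithm for the partition function of Ising models, up to the spectral threshold beyond which the problem is NP-hard.
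\end{abstract}

\section{Introduction}

The macroscopic properties of matter at equilibrium are integrals over a space whose dimension grows with the number of particles. Averages and free energies involve only the Boltzmann--Gibbs measure, whereas transport coefficients also involve a dynamics. We consider the Langevin dynamics on $\R^D\times\R^D$ with friction $\gamma>0$, mass and temperature being scaled to~1:
\[
dq_t=p_t\,dt,\qquad dp_t=-\nabla V(q_t)\,dt-\gamma p_t\,dt+\sqrt{2\gamma}\,dw_t .
\]
Its invariant measure is $\mu=\nu\otimes\kappa$, where $\nu(dq)=Z^{-1}e^{-V(q)}dq$ and $\kappa$ is the standard Gaussian measure. With adjoints taken in $L^2(\mu)$, its generator reads
\begin{equation}\label{eq:L}
\cL=\nabla_p^*\nabla_q-\nabla_q^*\nabla_p-\gamma\nabla_p^*\nabla_p .
\end{equation}
By the Green--Kubo formula, asymptotic variances and transport coefficients are of the form
\begin{equation}\label{eq:poisson}
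\mathcal{K}(R,S)=\int \Phi\, S\,d\mu,\qquad -\cL\Phi=R-\E_\mu[R],\qquad \E_\mu[\Phi]=0 .
\end{equation}

These quantities are usually estimated by Monte Carlo methods~\cite{Blassel}. The deterministic alternative is to expand $\Phi$ in a basis~\cite{Risken}. Roussel and Stoltz~\cite{RS} used hypocoercivity to prove the convergence of such Galerkin methods, with explicit rates for one particle in one dimension. They also pointed out the main limitation of the approach: the size of the basis is exponential in $D$. It is already a serious obstacle for $D=2$~\cite{PSV}. Recent structure-preserving schemes such as~\cite{DG} concern a fixed dimension, although the decay estimates for the dynamics itself are known to be dimension-free~\cite{Villani,CLW,FLL}.

We show that this exponential cost can be avoided. Three difficulties have to be overcome. No orthonormal basis of $L^2(\mu)$ is at hand when the particles interact. The solution $\Phi$ has to be smooth uniformly in $D$, although $\cL$ is not elliptic. Finally, the entries of the rigidity matrix are themselves Gibbs averages in dimension $D$. The last difficulty is the most serious one, since deterministic integration of general log-concave densities given by an oracle requires exponentially many queries~\cite{BF}. Sparse polynomial methods~\cite{CD} rely on variables of decreasing importance, while all particles play the same role here. For short range forces on a lattice one can truncate the system to a box of logarithmic size, but we assume no geometry at all.

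The same difficulty is well known for spin systems. Consider an Ising model whose coupling matrix has its spectrum in an interval of length smaller than~1. Markov chains then mix rapidly~\cite{BB,EKZ,AJKPV}, so that the partition function can be approximated by randomized algorithms. For any length larger than~1 the problem is NP-hard~\cite{GKK}. The deterministic algorithms we know of require additional structure, such as bounded degrees~\cite{Weitz,CFGZZ}, small absolute row sums~\cite{Barvinok}, or random couplings~\cite{Bencs}. Our method covers the whole spectral regime in quasi-polynomial time. To our knowledge, no deterministic subexponential algorithm was available in this generality.

Several ingredients are borrowed. The transport map is that of Kim and Milman~\cite{KM}, whose Lipschitz properties are studied in~\cite{MS}. Composing Gaussian tools with a transport map is common in uncertainty quantification~\cite{Marzouk}. Our covariance assumption comes from the theory of localization schemes~\cite{CE,BD}. A recursion over log-concave subproblems was used for randomized sampling in~\cite{Huang}. The cubature rule is the sum of moment-matching vectors used by Kane~\cite{Kane} (see also~\cite{KeMe}) for polynomial threshold functions. The main new idea is to identify a class of non-polynomial maps which this rule integrates accurately, and to prove that the class is stable under solving differential equations and taking expectations.

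\medskip

The results are stated in Section~\ref{s:results}. Section~\ref{s:cubature} is devoted to the cubature rule, and Section~\ref{s:transport} to the transport map and to static properties. The error estimates for the Galerkin method and its cost are derived in Section~\ref{s:galerkin}. Ising models are treated in Section~\ref{s:ising}. The regularity estimate for the Poisson equation is proved in the appendix.

\section{Setting and main results}\label{s:results}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$, and $L^2_0(\mu)$ for the functions of mean zero. For a matrix, $\|\cdot\|$ is the operator norm. The Euclidean (Hilbert--Schmidt) norm of a vector or tensor is $|\cdot|$. In any dimension, $G$ is a random vector with law $\kappa$, and the $H_\alpha$ are the Hermite polynomials, orthonormal for $\kappa$.

\begin{assumption}[Few-body interactions]\label{a:1}
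The potential is $V(q)=\sum_{i=1}^m c_iW_i(B_iq)$, with $c_i\in[0,1]$, $B_i\in\R^{r\times D}$ and $W_i\in C^\infty(\R^r)$. For some $A\geq1$,
\[
\|B_i\|\leq1,\qquad \sum_{i=1}^m c_iB_i^\top B_i\leq A\,\mathrm{Id},\qquad |\nabla W_i(0)|\leq A,\qquad \sup|\nabla^jW_i|\leq A^jj!\quad(j\geq2).
\]
\end{assumption}

\begin{assumption}[Bounded susceptibility]\label{a:2}
There is $\chi>0$ such that, for all $t\geq0$ and $\theta\in\R^D$, the measure $\nu_{t,\theta}(dq)\propto e^{-V(q)-t|q|^2/2+\theta\cdot q}\,dq$ can be normalized and satisfies $\mathrm{Cov}(\nu_{t,\theta})\leq\chi\,\mathrm{Id}$.
\end{assumption}

Assumption~\ref{a:1} allows pair and three-body forces on graphs of bounded degree, mean-field forces, and any quadratic form of bounded operator norm, however dense and frustrated. Assumption~\ref{a:2} holds when $\nabla^2V\geq\chi^{-1}\mathrm{Id}$, by the Brascamp--Lieb inequality. It also holds for non-convex potentials. Take for instance $V(q)=\sum_iU(q_i)-\frac12q^\top Jq$, with $U(y)=y^2/2+a\cos y$ and $J\geq0$. The one-dimensional measures $e^{-U(y)-ty^2/2+\theta y}dy$ have variances bounded by some $\chi_0$. The Gaussian decoupling of~\cite{BB} then gives $\chi=\chi_0/(1-\chi_0\|J\|)$ whenever $\chi_0\|J\|<1$.

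Throughout, $C$ and $c$ are positive constants which depend only on $A$, $r$, $\chi$ and, in statements on the dynamics, on $\gamma$. \emph{They never depend on $D$ or $m$.}

\paragraph{Galerkin space.}
In Section~\ref{s:transport} we construct a diffeomorphism $T$ of $\R^D$ such that $T(G)$ has law~$\nu$. The functions
\[
e_{\alpha\beta}(q,p)=H_\alpha(T^{-1}(q))\,H_\beta(p)
\]
therefore form an orthonormal basis of $L^2(\mu)$. Let $\cV_M\subset L^2_0(\mu)$ be spanned by those of total degree between $1$ and $M$. Its dimension is at most $(2D+1)^M$. For a small shift $s>0$, the approximate solution $\Phi_M\in\cV_M$ is defined by
\begin{equation}\label{eq:galerkin}
\forall f\in\cV_M,\qquad \langle f,(s-\cL)\Phi_M\rangle=\langle f,R\rangle .
\end{equation}

\begin{theorem}[Dimension-free error estimate]\label{t:1}
Suppose that Assumptions~\ref{a:1} and~\ref{a:2} hold. Let $R\in L^2_0(\mu)$ satisfy $\|\nabla^jR\|\leq A^jj!$ for all $j\geq0$. Then, for all $M\geq1$ and $s\in(0,1]$, the problem~\eqref{eq:galerkin} has a unique solution, and
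\[
\|\Phi_M-\Phi\|\leq C\left(s+s^{-1}e^{-cM^{1/6}}\right).
\]
\end{theorem}

The choice $s=e^{-cM^{1/6}/2}$ gives the rate announced in the abstract. An accuracy $\varepsilon$ thus requires $D^{O(\log^6(1/\varepsilon))}$ basis functions. Remark~\ref{r:lower} shows that only the power of the logarithm can be improved.

\paragraph{Computational cost.}
A \emph{local observable} is a function $P(p)\varphi(Bq)$, where $P$ is a monomial of degree at most $r$, $B\in\R^{r\times D}$, $\|B\|\leq1$, $|\varphi(0)|\leq A$ and $\sup|\nabla^j\varphi|\leq A^jj!$ for $j\geq1$. Examples are positions, momenta, kinetic energies and energy currents across a bond. Sums of local observables are handled by linearity. We count arithmetic operations on real numbers. An evaluation of an elementary function, or of $W_i$, $\nabla W_i$ or $\varphi$, counts as one operation. The constants $A,r,\chi$ are known to the algorithm.

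\begin{theorem}[Deterministic quasi-polynomial cost]\label{t:2}
Suppose that Assumptions~\ref{a:1} and~\ref{a:2} hold. Let $R,S$ be local observables, $\varepsilon\in(0,1/2]$ and $\ell=\log(Dm/\varepsilon)$. There is a deterministic algorithm which computes, with an error at most $\varepsilon$,
\begin{enumerate}
\item[(i)] the average $\E_\mu[R]$ and the free energy $-\log Z$, in at most $\exp(C\ell^6)$ operations;
\item[(ii)] the transport coefficient $\mathcal{K}(R,S)$, in at most $\exp(C\ell^{42})$ operations.
\end{enumerate}
\end{theorem}

This is a statement on complexity, and the algorithm is not meant to compete with Monte Carlo methods in practice. The exponents have not been optimized, and $C$ grows quickly with $A$ and $\chi$. Potentials on a torus and potentials with unbounded Hessian are not covered.

\section{A cubature rule in high dimension}\label{s:cubature}

Smoothness alone cannot make a cubature rule accurate in high dimension, because a function can be modified near a few distant nodes at little cost. We therefore need two notions. Regularity says that a map is close to a polynomial under $\kappa$. Admissibility says that it remains so under every measure with the same low order moments.

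\subsection{Regular maps}

For a smooth map $F:\R^d\to\R^{d'}$ and $j\geq1$, let
\[
\|F\|_j=\sup_x\sup_{|v|=1}\left|\nabla^j(v\cdot F)(x)\right|,\qquad \Theta_F(u)=\sum_{j\geq1}\|F\|_j\frac{u^j}{j!}.
\]
Thus $\|F\|_j$ bounds the norm of the operator $v\mapsto\nabla^j(v\cdot F)(x)$ from $\R^{d'}$ to $(\R^d)^{\otimes j}$, and $\|F\|_1$ is the Lipschitz constant. We say that $F$ is \emph{$\Lambda$-regular} if $\Theta_F(1/\Lambda)\leq1$. In this case, for $0\leq u\leq1/\Lambda$,
\begin{equation}\label{eq:reg}
\|F\|_j\leq\Lambda^jj!,\qquad \Theta_F(u)\leq\Lambda u,\qquad \Theta_F(u)\leq\|F\|_1u+(\Lambda u)^2 .
\end{equation}
Conversely, the first bound implies that $F$ is $2\Lambda$-regular.

The norm of a tensor product of operators between Hilbert spaces is the product of their norms. The Fa\`a di Bruno formula therefore gives, for a scalar function $f$ and a map $x$,
\begin{equation}\label{eq:faa}
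|\nabla^j(f\circ x)|\leq\sum_{\pi}\big(|\nabla^{|\pi|}f|\circ x\big)\prod_{I\in\pi}\|x\|_{|I|},
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,j\}$. Hence $\Theta_{F\circ x}\leq\Theta_F\circ\Theta_x$. In particular, if $F$ is $\Lambda$-regular with $\Lambda\geq1$ and $x$ is $\sigma$-regular, then $F\circ x$ is $\Lambda\sigma$-regular.

\begin{lemma}[Hermite truncation]\label{l:hermite}
Let $y:\R^N\to\R^r$ be $\sigma$-regular, and let $y_{<j}$ be its orthogonal projection in $L^2(\kappa)$ onto the polynomials of degree smaller than $j$. For $j\geq1$ and $p\geq2$,
\[
\|y-y_{<j}\|_{L^p(\kappa)}\leq\sqrt r\,(2\sqrt p\,j\sigma)^j .
\]
\end{lemma}

\begin{proof}
Let $f$ take values in a Euclidean space and have mean zero. The Maurey--Pisier inequality~\cite{Pisier} states that $\|f(G)\|_{L^p}\leq\frac\pi2\|\nabla f(G)\,G'\|_{L^p}$, where $G'$ is an independent copy of $G$. Integrating in $G'$ gives $\|f\|_{L^p}\leq2\sqrt p\,\|\nabla f\|_{L^p}$. For $f=y-y_{<j}$, the tensors $f,\nabla f,\dots,\nabla^{j-1}f$ have mean zero, and $|\nabla^jf|=|\nabla^jy|\leq\sqrt r\,\sigma^jj!$. It suffices to apply the inequality $j$ times.
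\end{proof}

\subsection{Admissible maps}

Fix an integer $k\geq2$ and write $\widehat y=y_{<k}$. Call a random vector $X\in\R^N$ \emph{matching} if its moments of order at most $2k^2$ are those of $G$. Define
\[
\sn{f}=\sup_{X\text{ matching}}\left(\E|f(X)|^2\right)^{1/2}.
\]
If $|f|^2$ is a polynomial of degree at most $2k^2$, then $\sn f=\|f\|_{L^2(\kappa)}$.

\begin{definition}\label{d:adm}
Let $\Lambda\geq1$. A map $F:\R^d\to\R^{d'}$ is \emph{$\Lambda$-admissible} if it is $\Lambda$-regular and if, for all $k\geq2$, $N\geq1$ and all $\sigma$-regular maps $x:\R^N\to\R^d$ with $\sigma\leq(\Lambda k^{3/2})^{-1}$,
\begin{equation}\label{eq:adm}
\sn{F\circ\widehat x-\widehat{F\circ x}}\leq\Lambda m\,2^{-k}.
\end{equation}
Here $m$ is the number of terms in the potential. We say \emph{admissible} when $\Lambda\leq C$.
\end{definition}

\begin{lemma}\label{l:basic}
The map $\nabla V$ is admissible, and so is $q\mapsto\varphi(Bq)$ for a local observable.
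\end{lemma}

\begin{proof}
Consider first a $K$-regular map $f$ on $\R^r$, with at most $r$ components and $K\geq1$. Let $\Lambda\geq12K\sqrt r$, and let $y:\R^N\to\R^r$ be $\sigma$-regular with $\sigma\leq(\Lambda k^{3/2})^{-1}$. We claim that
\begin{equation}\label{eq:gate}
\sn{f\circ\widehat y-\widehat{f\circ y}}\leq3\cdot2^{-k}.
\end{equation}
Let $\bar y=\E y(G)$, and let $f_k$ be the Taylor polynomial of $f$ at $\bar y$ of degree $k-1$. By~\eqref{eq:reg}, the following bound holds on the whole of $\R^N$:
\[
|f\circ\widehat y-f_k\circ\widehat y|\leq\varrho:=(K|\widehat y-\bar y|)^k .
\]
Lemma~\ref{l:hermite} with $p=2k$, used for $j=1$ and $j=k$, gives $\|\widehat y-\bar y\|_{L^{2k}}\leq6\sqrt r/\Lambda$. Since $\varrho^2$ is a polynomial of degree at most $2k^2$, we obtain $\sn\varrho=\|\varrho\|_{L^2}\leq2^{-k}$. Next, $f_k\circ\widehat y-\widehat{f\circ y}$ is a polynomial of degree at most $k^2$, so that
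\[
\sn{f_k\circ\widehat y-\widehat{f\circ y}}=\|f_k\circ\widehat y-\widehat{f\circ y}\|_{L^2}\leq\|\varrho\|_{L^2}+K\|\widehat y-y\|_{L^2}+\|f\circ y-\widehat{f\circ y}\|_{L^2}.
\]
The last two terms are each at most $4^{-k}$, by Lemma~\ref{l:hermite} applied to $y$ and to the $K\sigma$-regular map $f\circ y$. This proves~\eqref{eq:gate}. The choice $f=\varphi$, $y=Bx$ gives the statement on observables.

Now $\nabla V(q)=\sum_ic_iB_i^\top f_i(B_iq)$, where the maps $f_i=\nabla W_i$ are $K$-regular with $K=4A^2$. Summing~\eqref{eq:gate} over $i$ gives~\eqref{eq:adm}. To check regularity, take $v\in\R^D$ and $U\in(\R^D)^{\otimes j}$. Since $\|B_i\|\leq1$,
\[
\left|U\cdot\nabla^j(v\cdot\nabla V)\right|\leq K^jj!\sum_ic_i|B_iv|\,\left|(B_i\otimes\mathrm{Id}^{\otimes(j-1)})U\right|\leq AK^jj!\,|v|\,|U|,
\]
by the Cauchy--Schwarz inequality and $\sum_ic_iB_i^\top B_i\leq A\,\mathrm{Id}$.
\end{proof}

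The next lemma is the key step. In its last item, the constant does not depend on the number of iterations.

\begin{lemma}[Stability of admissible maps]\label{l:stab}
\begin{enumerate}
\item[(i)] An affine map whose linear part has norm at most $\Lambda$ is $\Lambda$-admissible. If $F$ and $F'$ are $\Lambda$- and $\Lambda'$-admissible, then $F+F'$ is $(\Lambda+\Lambda')$-admissible and $F'\circ F$ is $2\Lambda\Lambda'$-admissible.
\item[(ii)] Pointwise limits of $\Lambda$-admissible maps are $\Lambda$-admissible. So are averages $\int F_\omega\,\mathbb{P}(d\omega)$ of such maps, provided $F_\omega(0)$ is integrable.
\item[(iii)] Let the maps $F_l$ be $\Lambda$-admissible with $\|F_l\|_1\leq1/2$. Let the maps $E_n$ be affine with $\|E_n\|_1\leq2$, and let $\sum_{l<n}|\lambda_{nl}|\leq1$. Then the maps defined recursively by
\begin{equation}\label{eq:volterra}
\zeta_n=E_n+\sum_{l<n}\lambda_{nl}\,F_l\circ\zeta_l
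\end{equation}
are all $32\Lambda^3$-admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Hermite truncation is linear and commutes with affine maps. Together with~\eqref{eq:reg}, this settles the first two claims. For the third, the map $y=F\circ x$ is $\Lambda\sigma$-regular, and
\[
\sn{F'\circ F\circ\widehat x-\widehat{F'\circ y}}\leq\Lambda'\sn{F\circ\widehat x-\widehat y}+\sn{F'\circ\widehat y-\widehat{F'\circ y}}\leq(\Lambda\Lambda'+\Lambda')m2^{-k}.
\]

(ii) For averages we use Minkowski's inequality. A pointwise convergent sequence of $\Lambda$-regular maps converges locally uniformly with all derivatives, by Ascoli's theorem. The Hermite coefficients of its compositions with $x$ converge by dominated convergence. Both regularity and~\eqref{eq:adm} then pass to the limit by Fatou's lemma.

(iii) Set $u=1/(32\Lambda^2)$. If $\Theta_{\zeta_l}(u)\leq8u$ for $l<n$, then~\eqref{eq:reg} gives
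\[
\Theta_{\zeta_n}(u)\leq2u+4u+(8\Lambda u)^2=8u .
\]
By induction, all the maps $\zeta_n$ are $32\Lambda^2$-regular. Now let $x$ be $\sigma$-regular with $\sigma\leq(32\Lambda^3k^{3/2})^{-1}$, and put $y_n=\zeta_n\circ x$. Then~\eqref{eq:adm} applies to $F_l$ and $y_l$. Composing~\eqref{eq:volterra} with $x$ and truncating,
\[
\widehat{y_n}=E_n\circ\widehat x+\sum_{l<n}\lambda_{nl}\,\widehat{F_l\circ y_l}.
\]
We subtract this from~\eqref{eq:volterra} composed with $\widehat x$. The numbers $\delta_n=\sn{\zeta_n\circ\widehat x-\widehat{y_n}}$ satisfy
\[
\delta_n\leq\sum_{l<n}|\lambda_{nl}|\left(\tfrac12\delta_l+\Lambda m2^{-k}\right),
\]
so that $\delta_n\leq2\Lambda m2^{-k}$ by induction.
\end{proof}

\subsection{The cubature rule and its error}

\begin{prop}\label{p:cub}
Let $\Lambda\geq1$, $\ell\geq\log(2m)$ and $N\leq e^\ell$. One can construct in $\exp(C_\Lambda\ell^6)$ operations the law of a random vector $Y\in\R^N$ with at most $\exp(C_\Lambda\ell^6)$ atoms, all of norm at most $e^{C_\Lambda\ell}$, which has the following property. For every $\Lambda$-admissible map $F$ on $\R^N$, and every polynomial $P$ with $\deg P\leq\ell$ and $\|P\|_{L^2(\kappa)}\leq e^\ell$,
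\[
\big|\E[P(Y)F(Y)]-\E[P(G)F(G)]\big|\leq e^{-\ell},\qquad \E[P(Y)^2]=\E[P(G)^2].
\]
\end{prop}

\begin{proof}
Fix an integer $k\geq\max(2,\ell)$, and set $L=\lceil\Lambda^2k^3\rceil$ and $\sigma=L^{-1/2}$.

We first build a matching vector $X$ by recombination (see~\cite{LL}). In one dimension we take the Gauss--Hermite rule with $2k^2+1$ nodes, which are of size $O(k)$. We then add one coordinate at a time, by taking the product with this rule and removing nodes as follows. As long as the vectors of monomials of degree at most $2k^2$, evaluated at the nodes, are linearly dependent, we move the weights along a dependence relation until one of them vanishes. This preserves positivity and moments. At the end $X$ has at most $(N+1)^{2k^2}$ atoms, and the cost is polynomial in this number.

Let $Y=\sigma(X_1+\dots+X_L)$, with independent copies of $X$. We replace the $X_i$ one at a time by independent Gaussian vectors. All intermediate sums are matching. In one such step, condition on the sum $z_0$ of the other terms and set $x(z)=z_0+\sigma z$. This map is $\sigma$-regular and $\widehat x=x$, so that
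\[
\sn{F\circ x-\widehat{F\circ x}}\leq\Lambda m2^{-k}.
\]
The polynomial $(P\circ x)\,\widehat{F\circ x}$ has the same expectation for $X$ and for $G$. By the Cauchy--Schwarz inequality, the step changes the conditional expectation of $PF$ by at most $2\Lambda m2^{-k}\|P\circ x\|_{L^2(\kappa)}$. The mean square of the last norm with respect to $z_0$ is $\|P\|_{L^2(\kappa)}^2$. The total error is therefore at most $2L\Lambda m2^{-k}e^\ell$, which is smaller than $e^{-\ell}$ for some $k\leq C_\Lambda\ell$. Finally, $Y$ has at most $(N+1)^{2k^2L}\leq\exp(C_\Lambda\ell^6)$ atoms.
\end{proof}

\begin{remark}
The vector $X$ can be built in rational arithmetic. One rounds the Gauss--Hermite nodes to a number of digits polynomial in $k$ and recomputes the weights by interpolation, which keeps them positive. After each recombination, the weights are the unique solution of a linear system with rational data, so their size is controlled by Cramer's rule.
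\end{remark}

\section{Transport map and static properties}\label{s:transport}

Let $\psi(q)=|q|^2/2-V(q)$ and define, for $\rho\in(0,1]$,
\[
\psi_\rho(x)=\log\E\exp\psi\big(\rho x+\sqrt{1-\rho^2}\,G\big),\qquad v_\rho=\rho^{-1}\nabla\psi_\rho .
\]
The probability measure $\nu_\rho\propto e^{\psi_\rho}\kappa$ is the law of $\rho q+\sqrt{1-\rho^2}\,G$, where $q\sim\nu$ is independent of $G$. It interpolates between $\kappa$ and $\nu$. The Ornstein--Uhlenbeck equation satisfied by $e^{\psi_\rho}$ can be written in the two forms
\begin{equation}\label{eq:OU}
\partial_\rho\nu_\rho+\mathrm{div}(\nu_\rho v_\rho)=0,\qquad -\partial_\rho\psi_\rho=\mathrm{div}\,v_\rho+\rho|v_\rho|^2-x\cdot v_\rho .
\end{equation}

We call a map $F$ \emph{computable} if, for all $\ell\geq\log(2Dm)$ and $|x|\leq e^\ell$, the value $F(x)$ can be approximated within $e^{-\ell}$ by a deterministic algorithm in $\exp(C\ell^6)$ operations. Replacing $\ell$ by $C\ell$ a bounded number of times only changes the constant in this bound.

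\subsection{The velocity field}

\begin{lemma}\label{l:hess}
There is $A_1\in[1,C]$ such that $\|\nabla^2\psi_\rho\|\leq A_1\rho^2$ on $\R^D$ for all $\rho\in(0,1]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:basic}, $\|\nabla^2\psi\|\leq A_0$ for some $A_0\in[1,C]$. For $\rho<1$ and $b^2=1-\rho^2$, differentiation of the Gaussian integral gives
\[
\rho^{-2}\nabla^2\psi_\rho(x)=b^{-4}\mathrm{Cov}(\nu_{t,\theta})-b^{-2}\mathrm{Id},\qquad t=\rho^2/b^2,\quad\theta=\rho x/b^2 .
\]
If $b^2\geq1/(2A_0)$, the right-hand side is bounded by Assumption~\ref{a:2}. Otherwise, note that the potential of $\nu_{t,\theta}$ has Hessian $b^{-2}\mathrm{Id}-\nabla^2\psi$. By the Cram\'er--Rao and Brascamp--Lieb inequalities, the covariance lies between $(b^{-2}+A_0)^{-1}$ and $(b^{-2}-A_0)^{-1}$. The right-hand side then lies between $-A_0$ and $2A_0$.
\end{proof}

\begin{prop}\label{p:v}
The maps $v_\rho$ are admissible and computable, uniformly in $\rho\in(0,1]$. Moreover,
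\begin{equation}\label{eq:holder}
|v_\rho(x)|\leq C(|x|+Dm),\qquad |v_\rho(x)-v_{\rho'}(x)|\leq C(|x|+Dm)\,|\rho-\rho'|^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Consider $\rho<\rho'$ with $A_1(\rho'^2-\rho^2)\leq1/2$, and set $a=\rho/\rho'$ and $b=\sqrt{1-a^2}$. The semigroup property reads $e^{\psi_\rho(x)}=\E e^{\psi_{\rho'}(ax+bG)}$. Differentiating it, we find
\begin{equation}\label{eq:rec}
v_\rho(x)=\int v_{\rho'}(ax+by)\,\pi_x(dy),\qquad \pi_x(dy)\propto\exp\left(-\frac{|y|^2}2+\psi_{\rho'}(ax+by)\right)dy .
\end{equation}
Lemma~\ref{l:hess} gives $b^2\|\nabla^2\psi_{\rho'}\|\leq1/2$. The potential of $\pi_x$ therefore has Hessian between $1/2$ and $3/2$, and
\begin{equation}\label{eq:moment}
\Big(\int|y|^2\pi_x(dy)\Big)^{1/2}\leq2|v_{\rho'}(ax)|+\sqrt{2D}.
\end{equation}
Any $\rho$ is reached from $\rho'=1$ in at most $\lceil2A_1\rceil$ such steps. The map $v_1(q)=q-\nabla V(q)$ is admissible and computable, and it satisfies the first bound in~\eqref{eq:holder}. It is thus enough to show that these three properties pass from $v_{\rho'}$ to $v_\rho$.

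For the bound on $|v_\rho|$, this follows from~\eqref{eq:rec}, \eqref{eq:moment} and $\|v_{\rho'}\|_1\leq A_1\rho'$. The same facts give
\[
|v_\rho(x)-v_{\rho'}(x)|\leq A_1(\rho'-\rho)|x|+A_1\sqrt{\rho'^2-\rho^2}\int|y|\,\pi_x(dy).
\]
This proves the second bound in~\eqref{eq:holder} for close parameters. For the others it follows from the first bound.

\emph{Admissibility.} We approximate $\pi_x$ by the Euler scheme for the overdamped Langevin dynamics, with time step $h\leq1$ and noise $g=(g_0,\dots,g_{n-1})$:
\[
y_0=0,\qquad y_{l+1}=(1-h)y_l+hb\,\nabla\psi_{\rho'}(ax+by_l)+\sqrt{2h}\,g_l .
\]
For a potential with Hessian between $1/2$ and $3/2$, and standard Gaussian noise, \cite[Theorem~1]{DK} bounds the quadratic Wasserstein distance as
\begin{equation}\label{eq:W2}
\mathcal{W}_2(\mathrm{Law}(y_n),\pi_x)\leq(1-h/2)^n\Big(\int|y|^2\pi_x(dy)\Big)^{1/2}+5\sqrt{hD}.
\end{equation}
As functions of $(x,g)$, the points $\zeta_l=ax+by_l$ satisfy
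\[
\zeta_n=ax+b\sqrt{2h}\sum_{l<n}(1-h)^{n-1-l}g_l+\sum_{l<n}h(1-h)^{n-1-l}\,b^2\rho'\,v_{\rho'}(\zeta_l).
\]
This is of the form~\eqref{eq:volterra}. Indeed, the linear part has squared norm at most $a^2+2b^2\leq2$, and the map $b^2\rho'v_{\rho'}$ is admissible and $\frac12$-Lipschitz. By Lemma~\ref{l:stab}, the map
\[
F(x,g)=v_{\rho'}(\zeta_n(x,g))
\]
is admissible, with a constant independent of $h$ and $n$. So is $x\mapsto\E F(x,G)$. By~\eqref{eq:rec} and~\eqref{eq:W2}, the latter map converges pointwise to $v_\rho$ when $h\to0$ and $nh\to\infty$. Hence $v_\rho$ is admissible.

\emph{Computability.} Let $|x|\leq e^\ell$. By~\eqref{eq:moment} and~\eqref{eq:W2}, we can choose $h^{-1}$ and $n$ smaller than $e^{C\ell}$ so that $|\E F(x,G)-v_\rho(x)|\leq e^{-\ell}/3$. We apply Proposition~\ref{p:cub} to $F(x,\cdot)$, with $P=1$, $N=nD$ and $C\ell$ in place of $\ell$. At each of the $\exp(C\ell^6)$ nodes, we run the scheme with $n+1$ approximate evaluations of $v_{\rho'}$. By the $\frac12$-Lipschitz bound, errors of size $\delta$ in these evaluations perturb each $\zeta_l$ by at most $2\delta$. The same bound shows that all evaluation points have norm at most $e^{C\ell}$. Each evaluation therefore costs $\exp(C\ell^6)$ operations, and the total cost is of the same form.
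\end{proof}

\subsection{The transport map}

By~\eqref{eq:holder}, the field $v_\rho$ extends continuously to $\rho=0$. We define $T$ as the flow of $dx/d\rho=v_\rho(x)$ from $\rho=0$ to $\rho=1$.

\begin{prop}\label{p:T}
The law of $T(G)$ is $\nu$. The maps $T$ and $T^{-1}$ are admissible and computable, and $|T(0)|\leq CDm$.
\end{prop}

\begin{proof}
The field is globally Lipschitz in $x$, so the continuity equation in~\eqref{eq:OU} shows that its flow sends $\kappa$ to $\nu$. Split $[0,1]$ into $\lceil2A_1\rceil$ intervals of length $\tau\leq1/(2A_1)$. On each of them, the forward and backward explicit Euler schemes are of the form~\eqref{eq:volterra}, with $F_l=\pm\tau v_{\rho_l}$. Letting the time step go to $0$ and composing the resulting maps, Lemma~\ref{l:stab} shows that $T$ and $T^{-1}$ are admissible. By~\eqref{eq:holder} and Gronwall's lemma, $e^{C\ell}$ Euler steps with evaluations of accuracy $e^{-C\ell}$ give an error at most $e^{-\ell}$. The bound on $T(0)$ follows from Gronwall's lemma as well.
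\end{proof}

Since $T$ is Lipschitz, $\mu$ inherits the Gaussian Poincar\'e inequality:
\begin{equation}\label{eq:poincare}
\|f\|\leq C\|\nabla f\|\qquad\text{for all }f\in L^2_0(\mu)\cap H^1(\mu).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:2}(i)]
We have $\E_\mu[R]=\E[P(G)]\,\E[\varphi(BT(G))]$. The first factor is explicit. The second is the Gaussian integral of an admissible and computable map, to which Proposition~\ref{p:cub} applies.

For the free energy, note that $\psi_1(0)=-V(0)$ and that $\psi_\rho(0)\to\log Z-\frac D2\log(2\pi)$ as $\rho\to0$. The second equation in~\eqref{eq:OU} then gives
\[
\log Z=\frac D2\log(2\pi)-V(0)+\int_0^1\left(\mathrm{div}\,v_\rho(0)+\rho|v_\rho(0)|^2\right)d\rho .
\]
We replace the divergence by finite differences of step $\eta=e^{-C\ell}$, with an error at most $CD\eta$ by regularity. By~\eqref{eq:holder}, the new integrand is $\frac12$-H\"older with constant $e^{C\ell}$. A Riemann sum with $e^{C\ell}$ points therefore suffices.
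\end{proof}

\section{A priori error estimates for the Galerkin method}\label{s:galerkin}

\subsection{Regularity of the solution}

The potential has a bounded Hessian and~\eqref{eq:poincare} holds. By~\cite[Theorem~1 and Corollary~1]{RS}, the operator $s-\cL$ is then invertible on $L^2_0(\mu)$ for every $s\geq0$. We write $\Phi^s=(s-\cL)^{-1}R$, so that $\Phi^0=\Phi$. The following estimates are proved in the appendix.

\begin{prop}\label{p:reg}
Let $s\in[0,1]$. For any $R\in L^2_0(\mu)\cap H^1(\mu)$,
\begin{equation}\label{eq:H1}
\|\Phi^s\|+\|\nabla\Phi^s\|\leq C(\|R\|+\|\nabla R\|).
\end{equation}
If $R$ is as in Theorem~\ref{t:1}, then $\|\nabla^j\Phi^s\|\leq K^j(j!)^3$ for all $j\geq1$, with $1\leq K\leq C$.
\end{prop}

\subsection{Approximation and consistency errors}

\begin{proof}[Proof of Theorem~\ref{t:1}]
By~\eqref{eq:L},
\begin{equation}\label{eq:form}
\langle f,(s-\cL)f\rangle=s\|f\|^2+\gamma\|\nabla_pf\|^2,\qquad |\langle f,\cL f'\rangle|\leq(1+\gamma)\|\nabla f\|\,\|\nabla f'\| .
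\end{equation}
The first relation shows that~\eqref{eq:galerkin} has a unique solution. Let $\Pi_M$ be the orthogonal projector onto $\cV_M$.

\emph{Approximation error.} The map $(g,p)\mapsto(T(g),p)$ is $\Lambda$-regular with $1\leq\Lambda\leq C$, and it sends the Gaussian measure to $\mu$. Set $f(g,p)=\Phi^s(T(g),p)$. We use~\eqref{eq:faa}, Proposition~\ref{p:reg}, and the identity $\sum_\pi|\pi|!\prod_{I\in\pi}|I|!=2^{j-1}j!$, to get
\[
\|\nabla^jf\|_{L^2(\kappa)}\leq(2K\Lambda)^j(j!)^3 .
\]
Let $f_i$ be the component of degree $i$ in the Hermite expansion of $f$. Then $\|\nabla^jf\|^2_{L^2(\kappa)}=\sum_ii(i-1)\cdots(i-j+1)\|f_i\|^2_{L^2(\kappa)}$. For $1\leq j\leq M/2$, it follows that
\[
\Big(\sum_{i>M}i\,\|f_i\|_{L^2(\kappa)}^2\Big)^{1/2}\leq\sqrt M\left(2K\Lambda j^3\sqrt{2/M}\right)^j .
\]
For $M$ large, we choose the largest $j$ for which the bracket is at most $e^{-1}$. This $j$ is of order $M^{1/6}$. Since $T^{-1}$ is Lipschitz, we obtain
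\begin{equation}\label{eq:approx}
\|\nabla(1-\Pi_M)\Phi^s\|\leq Ce^{-cM^{1/6}} .
\end{equation}
For bounded $M$ this follows from~\eqref{eq:H1}. The same change of variables gives the inverse inequality $\|\nabla u\|\leq C\sqrt M\|u\|$ for $u\in\cV_M$.

\emph{Consistency error.} Let $u=\Phi_M-\Pi_M\Phi^s\in\cV_M$. By~\eqref{eq:galerkin} and~\eqref{eq:form},
\[
s\|u\|^2\leq\langle u,(s-\cL)u\rangle=-\langle u,\cL(1-\Pi_M)\Phi^s\rangle\leq C\sqrt M\,\|u\|\,e^{-cM^{1/6}} .
\]
Together with~\eqref{eq:approx} and~\eqref{eq:poincare}, this gives $\|\Phi_M-\Phi^s\|\leq Cs^{-1}e^{-cM^{1/6}}$ for a smaller $c$.

\emph{Bias due to the shift.} Since $(s-\cL)(\Phi^s-\Phi)=-s\Phi$, two applications of~\eqref{eq:H1} give $\|\Phi^s-\Phi\|\leq Cs$.
\end{proof}

\begin{remark}[A lower bound on the size of the basis]\label{r:lower}
Take $V(q)=|q|^2/2$, and let $\mathcal{H}_M$ be spanned by the Hermite polynomials in $(q,p)$ of degree exactly $M$. This space is stable under $\cL$. On it, $\|\cL f\|\leq(1+\gamma)M\|f\|$ and $\|\nabla^jf\|\leq M^{j/2}\|f\|\leq j!\,e^{\sqrt M}\|f\|$. The solutions associated with the observables of Theorem~\ref{t:1} therefore fill the ball of $\mathcal{H}_M$ of radius $e^{-\sqrt M}/((1+\gamma)M)$. A linear space which approximates all of them with a smaller error has dimension at least $\dim\mathcal{H}_M=\binom{2D+M-1}{M}$. For a fixed small $\varepsilon$ and $D\to\infty$, any Galerkin space thus needs $D^{c\log^2(1/\varepsilon)}$ elements.
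\end{remark}

\subsection{Rigidity matrix and total cost}

\begin{proof}[Proof of Theorem~\ref{t:2}(ii)]
By Proposition~\ref{p:T} and the Leibniz rule, a local observable satisfies $\|\nabla^jR\|\leq CDm\,(2A)^jj!$ for $j\geq0$. We apply Theorem~\ref{t:1} to $(R-\E_\mu[R])/(CDm)$, with $2A$ in place of $A$. It provides $s\geq e^{-C\ell}$ and $M\leq C\ell^6$ such that $|\langle\Phi_M,S\rangle-\mathcal{K}(R,S)|\leq\varepsilon/2$.

The linear system~\eqref{eq:galerkin} has size at most $(2D+1)^M\leq\exp(C\ell^7)$. By~\eqref{eq:form}, the inverse of its matrix has norm at most $1/s$. It therefore suffices to know the entries of the matrix, and the coefficients of $R$ and $S$, within $\exp(-C\ell^7)$.

By~\eqref{eq:L}, the rigidity matrix is
\[
\langle e_{\alpha\beta},-\cL e_{\alpha'\beta'}\rangle=\gamma(\beta_1+\dots+\beta_D)\,\delta_{\alpha\alpha'}\delta_{\beta\beta'}+\sum_{i=1}^D\left(\mathbf{Q}^i_{\alpha'\alpha}\mathbf{P}^i_{\beta\beta'}-\mathbf{Q}^i_{\alpha\alpha'}\mathbf{P}^i_{\beta'\beta}\right),
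\]
where $\mathbf{P}^i_{\beta\beta'}=\E[(H_\beta\,\partial_iH_{\beta'})(G)]$ is explicit and
\[
\mathbf{Q}^i_{\alpha\alpha'}=\sum_{j=1}^D\E\left[(H_\alpha\,\partial_jH_{\alpha'})(G)\;\partial_i(T^{-1})_j(T(G))\right].
\]
Let $u_i$ be the $i$th coordinate vector. The last factor differs by at most $C\eta$ from the difference quotient
\[
\eta^{-1}\left[(T^{-1})_j(T(G)+\eta u_i)-G_j\right],
\]
and the expression in brackets is an admissible and computable function of $G$. The polynomial $H_\alpha\partial_jH_{\alpha'}$ has degree at most $2M$. Its $L^2(\kappa)$ norm is at most $\sqrt M\,3^M$, by hypercontractivity. We take $\eta=\exp(-C\ell^7)$ and use Proposition~\ref{p:cub} with $C\ell^7$ in place of $\ell$. This gives each entry to the required accuracy in $\exp(C\ell^{42})$ operations.

The coefficients $\langle e_{\alpha\beta},R\rangle=\E[H_\alpha(G)\varphi(BT(G))]\,\E[(H_\beta P)(G)]$, and those of $S$, are computed in the same way. The system is finally solved by Gaussian elimination.
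\end{proof}

\section{Application to Ising models}\label{s:ising}

For a symmetric matrix $J\in\R^{D\times D}$ and a field $\xi\in\R^D$, consider
\[
Z(J,\xi)=\sum_{x\in\{-1,1\}^D}\exp\left(\tfrac12x^\top Jx+\xi\cdot x\right),
\]
and let $\Sigma(J,\xi)$ be the covariance matrix of the spins. Adding a multiple of the identity to $J$ multiplies $Z$ by a known factor, so we may suppose that $J$ is positive semidefinite.

\begin{corollary}\label{c:ising}
Suppose that $0\leq J\leq A\,\mathrm{Id}$ and that one of the following conditions holds:
\begin{enumerate}
\item[(a)] $\|J\|\leq1-\delta$ for some $\delta>0$;
\item[(b)] $\|\Sigma(\tau J,\xi')\|\leq\chi_0$ for all $\tau\in[0,1]$ and $\xi'\in\R^D$;
\item[(c)] $J_{ij}\geq0$ for $i\neq j$, and $\|\Sigma(J,0)\|\leq\chi_0$.
\end{enumerate}
Then, for any $\xi\in\R^D$ and $\varepsilon\in(0,1/2]$, a deterministic algorithm computes $\log Z(J,\xi)$ within $\varepsilon$ in $\exp(C\log^6(D/\varepsilon))$ operations. The constant $C$ depends only on $A$ and on $\delta$ or $\chi_0$.
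\end{corollary}

Condition~(a) covers every coupling matrix whose spectrum lies in an interval of length $1-\delta$. By~\cite{GKK}, this range cannot be extended beyond length~1 unless NP has quasi-polynomial algorithms. Condition~(c) covers ferromagnets with fields of arbitrary signs, as long as the susceptibility at zero field is bounded.

\begin{proof}
Write $J=E^\top E$ by a Cholesky factorization. The Hubbard--Stratonovich identity reads
\[
Z(J,\xi)=(2\pi)^{-D/2}\int e^{-V(q)}dq,\qquad V(q)=\frac{|q|^2}2-\sum_{i=1}^D\log\left[2\cosh\left((E^\top q)_i+\xi_i\right)\right].
\]
The function $\tanh$ is holomorphic and bounded in the strip $|\mathrm{Im}\,z|\leq\pi/4$. By Cauchy's estimates, Assumption~\ref{a:1} holds with $r=1$, $m=2D$ and a constant depending only on $A$. The matrices $B_i$ are the rows of $\mathrm{Id}$ and of $A^{-1/2}E^\top$. In view of Theorem~\ref{t:2}(i), it remains to check Assumption~\ref{a:2}.

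In case~(a), $\nabla^2V\geq\mathrm{Id}-EE^\top\geq\delta\,\mathrm{Id}$, and we can take $\chi=1/\delta$.

In case~(b), set $\tau=1/(1+t)$. The measure $\nu_{t,\theta}$ is the law of $\tau(Ex+\theta)+\sqrt\tau\,G$, where $x$ is independent of $G$ and follows the Ising model with coupling $\tau J$ and field $\xi+\tau E^\top\theta$. Its covariance is therefore at most $1+A\chi_0$.

Case~(c) reduces to~(b), as observed in~\cite{BD}. For ferromagnetic couplings,
\[
0\leq\Sigma_{ij}(\tau J,\xi')\leq\Sigma_{ij}(\tau J,0)\leq\Sigma_{ij}(J,0),
\]
by the FKG inequality, the inequality of Ding, Song and Sun~\cite{DSS}, and Griffiths' inequality, respectively. The operator norm is monotone on matrices with nonnegative entries.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{p:reg} (dimension-free regularity)}

We apply the mixed term of Villani's method~\cite{Villani} to derivatives of all orders, keeping track of the constants. Let $\mathcal{C}$ be the space of smooth functions of mean zero whose derivatives grow at most polynomially. Fix $s_*\geq1$, on which $C$ may depend in the first step below. Take $s\in[0,s_*]$, $\Phi\in\mathcal{C}$ and $R=(s-\cL)\Phi$. Set
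\[
a_j=\|\nabla^j\Phi\|,\qquad r_j=\|\nabla^jR\|,\qquad \Gamma_j=(s-\cL)\nabla^j\Phi,
\]
where $\cL$ acts on tensors componentwise.

\paragraph{A priori estimates.}
We have $\cL=\mathsf b\cdot\nabla+\gamma\Delta_p$. By Lemma~\ref{l:basic}, the drift $\mathsf b=(p,-\nabla V-\gamma p)$ is $\Lambda$-regular with $1\leq\Lambda\leq C$. By the Leibniz rule, $\Gamma_j-\nabla^jR$ is a sum over $1\leq l\leq j$ of $\binom jl$ terms, in each of which $\nabla^l\mathsf b$ is contracted with one index of $\nabla^{j-l+1}\Phi$. Hence
\begin{equation}\label{eq:Gamma}
\|\Gamma_j\|\leq j\Lambda a_j+u_j,\qquad u_j=r_j+\sum_{l=2}^j\frac{j!}{(j-l)!}\Lambda^la_{j-l+1}.
\end{equation}

Fix $j\geq1$. Let $X=\nabla_q\nabla^{j-1}\Phi$, $Y=\nabla_p\nabla^{j-1}\Phi$ and $y=\|Y\|$, so that $a_j^2=\|X\|^2+y^2$. The tensors $(s-\cL)X$ and $(s-\cL)Y$ are blocks of $\Gamma_j$. The identity in~\eqref{eq:form}, applied to $\nabla^{j-1}\Phi$, $X$ and $Y$, gives
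\begin{equation}\label{eq:energy}
\gamma y^2\leq a_{j-1}\|\Gamma_{j-1}\|,\qquad \gamma\|\nabla_pX\|^2\leq a_j\|\Gamma_j\|,\qquad \gamma\|\nabla_pY\|^2\leq y\|\Gamma_j\| .
\end{equation}
The commutation relation $[\nabla_p,\cL]=\nabla_q-\gamma\nabla_p$ yields
\begin{equation}\label{eq:X}
X=(s-\cL)Y+\gamma Y-\nabla_p\Gamma_{j-1}.
\end{equation}
The derivatives of $\mathsf b$ do not depend on $p$. When the expansion of $\Gamma_{j-1}$ is differentiated in $p$, the terms with $l=1$ therefore involve only $Y$, so that $\|\nabla_p\Gamma_{j-1}\|\leq j\Lambda y+u_j$. Moreover, by polarization of the identity in~\eqref{eq:form},
\[
\langle X,(s-\cL)Y\rangle=-\langle(s-\cL)X,Y\rangle+2s\langle X,Y\rangle+2\gamma\langle\nabla_pX,\nabla_pY\rangle .
\]
Taking the scalar product of~\eqref{eq:X} with $X$ and using~\eqref{eq:energy}, we obtain
\[
\|X\|^2\leq\left(y+2\sqrt{a_jy}\right)\|\Gamma_j\|+(2s+\gamma+j\Lambda)\,a_jy+a_ju_j .
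\]
Since $y\leq a_j$, this and~\eqref{eq:Gamma} give $a_j^2\leq C(j\,a_j^{3/2}y^{1/2}+a_ju_j)$. By Young's inequality,
\[
a_j\leq C(j^2y+u_j).
\]
For $j=1$, we have $y^2\leq Ca_1r_0$ by~\eqref{eq:energy} and~\eqref{eq:poincare}. For $j\geq2$, we have $y\leq C(ja_{j-1}+u_{j-1})$ by~\eqref{eq:energy} and~\eqref{eq:Gamma}. Therefore
\begin{equation}\label{eq:apriori}
a_0+a_1\leq C(r_0+r_1),\qquad a_j\leq C\left(j^3a_{j-1}+j^2u_{j-1}+u_j\right)\quad(j\geq2).
\end{equation}

\paragraph{Extension to the actual solution.}
Fix $n\geq1$. All derivatives of $\mathsf b$ are bounded, and hence so are those of the stochastic flow on bounded time intervals. Since $\mu$ is invariant, the semigroup $e^{t\cL}$ is strongly continuous on $H^n(\mu)\cap L^2_0(\mu)$. It preserves the dense subspace $\mathcal{C}$, which is therefore a core. The inequalities~\eqref{eq:apriori} with $j\leq n$ thus hold on the whole domain of the generator in this space. They imply
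\[
\|\Phi\|_{H^n}\leq C_{n,s_*}\|(s-\cL)\Phi\|_{H^n},\qquad s\in[0,s_*].
\]
Choose $s_*$ larger than the growth bound of the semigroup, so that $s_*$ belongs to the resolvent set. By the uniform estimate and Neumann series, the whole interval $[0,s_*]$ does. Consequently $\Phi^s\in H^n(\mu)$ whenever $R\in H^n(\mu)$. For $s\in[0,1]$, the function $\Phi^s$ then satisfies~\eqref{eq:apriori} for $j\leq n$, with the constants obtained for $s_*=1$. This proves~\eqref{eq:H1}.

\paragraph{Growth of the derivatives.}
Suppose that $r_j\leq A^jj!$ for all $j$. We prove by induction that $a_j\leq K^j(j!)^3$, for a large constant $K\geq\max(A,2\Lambda)$. The case $j=1$ is~\eqref{eq:H1}. For $2\leq l\leq j$,
\[
\frac{j!}{(j-l)!}\big((j-l+1)!\big)^3\leq j\cdot j!\,\big((j-1)!\big)^2\leq(j!)^3 .
\]
If the bound holds up to $j-1$, then $u_i\leq(A+2\Lambda^2)K^{i-1}(i!)^3$ for $1\leq i\leq j$. By~\eqref{eq:apriori}, $a_j\leq CK^{j-1}(j!)^3$ with $C$ independent of $K$ and $j$. It suffices to take $K\geq C$. \qed

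\end{document}
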